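# A grid theorem for abstract connectivity systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a grid theorem for connectivity functions whose elements can be removed in two dual ways. These include all matroids, all graphs with their cut-rank, and all symmetric, skew-symmetric and Hermitian matrices over arbitrary fields. Every minor-closed class of such systems with tangles of unbounded order contains either arbitrarily large uniform systems or arbitrarily large systems that have the connectivity of a square grid, up to a constant factor. Every tangle of large order points to a minor of one of these two kinds.

## 1 Introduction

What is a highly connected region of a graph made of? Robertson and Seymour [16, 17] answered this with three theorems. The tangles of a graph can be separated from each other in a tree-like way. A graph without a large tangle has small branch-width. And every large tangle points to a large grid minor.

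Diestel, Hundertmark and Lemanczyk [4] showed that the first theorem needs only a submodular order function on an abstract universe of separations, and Diestel and Oum [5] found an abstract form of the second. But an abstract tangle merely points somewhere, and [4] ends by asking for a concrete object that it points to. In graphs a weighted vertex set will do [6], although this says nothing about the shape of the region.

The third theorem, which does describe that shape, has been extended only one structure at a time.

**Theorem 1** [9]. *For every finite field $\mathbb F$ and every $m$, each $\mathbb F$-representable matroid of sufficiently large branch-width has the cycle matroid of the $m\times m$ grid as a minor.*

Geelen, Kwon, McCarty and Wollan [12] proved an analogue for vertex-minors and rank-width. Lists of unavoidable minors were conjectured for arbitrary matroids by Johnson, Robertson and Seymour (see [7]), and for pivot-minors of graphs by Oum [14].

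Our aim is an abstract grid theorem. A *system*, defined in Section 2, is a connectivity function $\lambda$ on a finite set $E$ together with two dual ways of removing each element. Removing elements yields its *minors*. Matroids are systems, and so are symmetric, skew-symmetric and Hermitian matrices over any field. We assume no representation of any kind.

For disjoint $S,T\subseteq E$ let $\kappa(S,T)=\min\{\lambda(X): S\subseteq X\subseteq E\setminus T\}$. A system is *uniform* if $\lambda(X)=\min(|X|,|E\setminus X|)$ for all $X$. For a set $U$ of vertices of the $m\times m$ grid, let $\partial U$ be the set of edges with exactly one end in $U$. A *$c$-grid of size $m$* is a system with at most $cm^2$ elements that contains distinct *roots* $x_v$, one for each vertex $v$ of this grid, such that for every $U$
$$|\partial U|/c\;\le\;\kappa\big(\{x_v:v\in U\},\{x_v:v\notin U\}\big)\;\le\;c\,|\partial U| .$$
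So the order of a set grows with its volume in a uniform system, and with its perimeter in a grid.

**Theorem 2.** *A minor-closed class of systems has unbounded branch-width if and only if it contains arbitrarily large uniform systems or, for some $c$, arbitrarily large $c$-grids.*

The minor can be found inside any given tangle. It then decides the separations of low order by majority vote. Geelen, Gerards and Whittle [10] localised Theorem 1 in a similar way.

**Theorem 3.** *For every integer $n$ and every function $f\colon\mathbb N\to\mathbb N$ there is a $k$ with the following property. For every $k$-tangle $\tau$ of a system there is a minor $G$ such that*

1. *$G$ is uniform with at least $n$ elements, or is a $c$-grid of size at least $f(c)$ for some $c$;*
2. *every small side $X\in\tau$ contains at most $10^{\lambda(X)}$ elements of $G$.*

For matrices we obtain the following.

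**Theorem 4.** *Let $\mathcal A$ be a class of symmetric, skew-symmetric or Hermitian matrices, over any fields, with unbounded rank-width. Then the pivot-minors of its members include arbitrarily large uniform matrices or, for some $c$, arbitrarily large $c$-grids. If $\mathcal A$ is a class over one finite field, the second outcome holds.*

These theorems determine the unavoidable connectivity functions up to a constant factor, which depends on the class. They do not identify the minors up to isomorphism, as Theorem 1 does and as the two conjectures ask. We obtain no explicit bounds.

The plan of the proof, which plays few connections off against many until a clique-like structure appears, goes back to [3] and [9]. The alternative between stars and paths is inspired by [12]. The main new step is Lemma 4.1, which replaces the rerouting of paths and the finiteness of the field.

Section 2 introduces systems. Section 3 finds uniform systems and grids in three periodic structures, and Section 4 shows that one of these structures is unavoidable. Section 5 gives the applications, and Section 6 an open problem.

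## 2 Systems and their minors

### 2.1 Systems

Give every element of a finite set $E$ two *halves*, and write $\bar x$ for the other half of the element with half $x$. A *system* on $E$ is a matroid $N$ on the set of all halves such that $x\mapsto\bar x$ is an isomorphism from $N$ to its dual. Its rank is thus $|E|$. In ranks, closures, restrictions and contractions, a set $X\subseteq E$ stands for all halves of its elements. The *order* of $X$ is
$$\lambda(X)=r(X)-|X| .$$
By self-duality, $2\lambda(X)$ is the usual matroid connectivity of the set of halves of $X$. Hence $\lambda$ is symmetric and submodular, and $\lambda(X)\le|X|$.

A *choice* for $Y\subseteq E$ is a set $P$ consisting of one half of each element of $Y$. *Removing $Y$ by $P$* gives the system $N\circ P=N/P\setminus\bar P$ on $E\setminus Y$. These systems are the *minors* of $N$.

In the language of [4], the sets of halves form a universe with involution $X\mapsto(\text{complement of }\bar X)$ and submodular order function $2r(X)-|X|+|E|$. The choices are its small separations, and the minors are the intervals between a small separation and its inverse.

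**Example 1.** For a matroid $M$ take $N=M\oplus M^*$. Then $\lambda$ is the connectivity function of $M$, and the two removals are contraction and deletion.

**Example 2.** For a symmetric, skew-symmetric or Hermitian matrix $A$ let $N$ be represented by $[\,I\mid A\,]$. Then $\lambda(X)$ is the rank of $A[X,E\setminus X]$. The minors correspond to the *pivot-minors* of $A$, the principal submatrices of its principal pivot transforms. Systems are thus a coordinate-free version of Bouchet's isotropic systems [1] and Oum's Lagrangian chain-groups [15].

**Example 3.** Every integer-valued connectivity function with $\lambda(\{e\})\le1$ for all $e$ comes from a system. Place two points freely on each line of the self-dual polymatroid $\lambda(X)+|X|$, as in [13].

Write $\sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y)$. If $P$ is a choice for $Y$ and $X\subseteq E\setminus Y$, then
$$\lambda_{N\circ P}(X)=\lambda(X)-\sqcap(X,P)\qquad\text{and}\qquad \sqcap(E\setminus Y,P)=\lambda(Y).\tag{1}$$
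The second equation is the case $X=E\setminus Y$ of the first. So removing $Y$ lowers the order of such a set $X$ by at most $\lambda(Y)$. For arbitrary $X$ we have $\lambda(X)-|Y|\le\lambda_{N\circ P}(X\setminus Y)\le\lambda(X)$.

Let $Y_1,\dots,Y_k\subseteq E$ be disjoint, and let $\mu_i$ be the connectivity function of the matroid $N_i=(N/(Y_1\cup\dots\cup Y_{i-1}))|Y_i$. We have $r(X)\ge\sum_i r_{N_i}(X\cap Y_i)$, with equality for $X=\bigcup Y_i$. Therefore
$$2\lambda(X)\ge\sum_i\mu_i(X\cap Y_i).\tag{2}$$

### 2.2 Bases

A *basis* of a system is a choice $B=\{B_e:e\in E\}$ that is a basis of its matroid. If a half is a loop, then the other half is a coloop and both removals give the same minor. Hence every independent choice extends to a basis, and every minor arises from an independent choice.

A system with a distinguished basis $B$ is *based*. To *delete* $X$ is to remove it by $B_X=\{B_e:e\in X\}$. The result $N-X$ is again based, and is called *induced*. Every based minor of $N$ is induced for a suitable basis of $N$.

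For $X,Y\subseteq E$ put
$$\operatorname{rk}(X,Y)=r_{N/(B\setminus B_X)}(\bar B_Y).$$
In Example 2 this is the rank of $A[X,Y]$, and in general it behaves like a matrix rank (compare [18]). It is symmetric, it is a matroid rank function in each argument, and it is unchanged when other elements are deleted. Moreover $\lambda(X)=\operatorname{rk}(X,E\setminus X)$.

Call $v$ *new over $Y$ on $X$* if $\operatorname{rk}(Y+v,X)>\operatorname{rk}(Y,X)$. For $v\notin Y$ this means that
$$B_v\in\operatorname{cl}\big(\bar B_X\cup B_{E\setminus(Y+v)}\big).\tag{3}$$
So $v$ remains new if $X$ grows or $Y$ shrinks. In particular, $k$ elements each of which is new over its predecessors on some subset of $X$ have rank $k$ to $X$.

### 2.3 Words

Let $S,T\subseteq E$ be disjoint and $F=E\setminus(S\cup T)$. Given a linear order of $F$, a *prefix* is the union of $S$ with an initial segment of $F$. We call $N$ a *word of width $D$ from $S$ to $T$* if all prefixes have order $D$ and every $e\in F$ has a *cutting half* $c_e$ that is spanned both by the prefix before $e$ and by the elements after $e$ (including $T$). The other half, the *linking half* $l_e$, is then spanned by neither set.

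The following is Tutte's linking theorem [19] with its familiar nested separations; compare [2].

**Lemma 2.1.** *Every $e\in F$ has at most one half whose removal lowers $\kappa(S,T)$. If every $e\in F$ has such a half, then $N$ is a word of width $\kappa(S,T)$ with these as its cutting halves.*

*Proof.* Call $A$ *tight* if $S\subseteq A\subseteq E\setminus T$ and $\lambda(A)=\kappa(S,T)$. Tight sets are closed under union and intersection. Suppose removing $e$ by $x$ lowers $\kappa(S,T)$. By (1) there is a set $A_x\not\ni e$ such that $A_x$ and $A_x+e$ are tight and $x$ is spanned both by $A_x$ and by $E\setminus(A_x+e)$. If $A_{\bar x}$ exists too, then adding $e$ to the tight set $A_x\cup A_{\bar x}$ lowers its order, which is impossible.

Now suppose every $e$ has such a half. Uncrossing with $A_x$ and $A_x+e$ shows that a maximal chain of tight sets runs from $S$ to $E\setminus T$ in steps of one element. Let $A,A+e$ be such a step. The two halves of $e$ have rank 1 over $A\cap A_x$ and also over $A_x$. As $A_x$ spans $x$, so does $A\cap A_x$, and hence $A$. By symmetry, $E\setminus(A+e)$ spans $x$. ∎

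In a word, the set $l(F)$ of linking halves is independent and skew to $S$, so $\kappa(S,T)=D$. A *linking basis* is a basis containing $l(F)$. Deleting elements of $F$ with respect to it yields another word of width $D$.

The *height* of $Y\subseteq F$ is $\operatorname{ht}(Y)=\operatorname{rk}(Y,S\cup T)$, taken in a linking basis. It is the rank of $c(Y)$ in $N/l(F)$.

Let $H$ be the graph on $F$ that joins $s$ to a later $t$ if $c_t\notin\operatorname{cl}(S\cup l(F-s))$. If $I$ is an interval of $F$ and $A$ is the prefix before it, then $l(I)$ is a basis of $(N/A)|I$. The fundamental circuit of $c_t$ there consists of $c_t$ and the $l_s$ for the earlier neighbours $s\in I$ of $t$.

**Lemma 2.2.** *The following hold in a word of width $D$ with a linking basis.*

1. *$\operatorname{ht}(F)\le2D$, and removing $Y\subseteq F$ by its cutting halves lowers $\kappa(S,T)$ by at most $\operatorname{ht}(Y)$.*
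2. *For an interval $I$, every union $K$ of components of $H[I]$ has $\lambda(K)\le2D$.*
3. *If $k$ edges $s_it_i$ of $H$ lie in disjoint intervals, then $\operatorname{rk}(\{s_i\}_i,\{t_i\}_i)\ge k/2-|S\cup T|$.*
4. *If $s_it_i$ $(i\le k)$ are edges with $s_i<t_i$ and $t_1<\dots<t_k$, and $s_it_j$ is not an edge for $i<j$, then $k\le2D$. In particular, induced paths in $H$ have length bounded in terms of $D$.*

*Proof.* (1) We have $\operatorname{ht}(F)=\lambda(F)\le\lambda(S)+\lambda(T)$. After deleting $F\setminus Y$, the set $Y$ has order $\operatorname{ht}(Y)$, so equation (1) applies.

(2) Over the prefix $A$ before $I$ the set $K$ has rank $|K|$, and $\sqcap(K,A)\le2D$.

(3) Delete the rest of $F$. Apply inequality (2) to $X=S\cup\{s_i\}_i$ and the sequence of sets $S,\{s_1,t_1\},\{s_2,t_2\},\dots$ in their order. This gives $\lambda(X)\ge k/2$.

(4) Suppose $c_{t_i}$ is spanned by $l(F)$ and the $c_{t_j}$ with $j>i$. The linking halves before $t_i$ are skew to the elements from $t_i$ on, so they are not needed. The remaining halves lie in $\operatorname{cl}(S\cup l(F-s_i))$, while $c_{t_i}$ does not. This contradiction shows that the $t_i$ have height $k$. ∎

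### 2.4 Tangles

Let $k\ge2$. A *$k$-tangle* is a family of sets of order $<k$, its *small sides*, that contains all singletons, contains one of $X$ and $E\setminus X$ whenever $\lambda(X)<k$, and has no three members covering $E$. The branch-width of $\lambda$ is at least $k$ if and only if there is a $k$-tangle [17].

Call a system *$k$-good* if $|E|\ge k$ and $\min(|X|,|E\setminus X|)\le10^{\lambda(X)}$ whenever $\lambda(X)<k$. The next lemma adapts an argument of [8].

**Lemma 2.3.** *For every $k$-tangle $\tau$ of a system there is a minor $N$ with a $k$-tangle $\sigma$ such that $X\cap E(N)\in\sigma$ for all $X\in\tau$, and $|A|\le10^{\lambda_N(A)}$ for all $A\in\sigma$. In particular, $N$ is $k$-good.*

*Proof.* Choose $N$ minimal with the first property, and write $\lambda=\lambda_N$. Suppose $A\in\sigma$ violates the second, with $\ell=\lambda(A)$ minimum. Let $e\in A$ have halves $x,\bar x$, and put $A'=A-e$.

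Suppose $A'$ is a union of three sets $X_i$ of order $<\ell$ in $N\circ x$, and also of three sets $Y_j$ of order $<\ell$ in $N\circ\bar x$. Submodularity of $r$, applied to $X_i+x$ and $Y_j+\bar x$, gives
$$\lambda(X_i\cap Y_j)+\lambda(X_i\cup Y_j+e)\le2\ell-1 .$$
One of these two subsets of $A$ thus has order $<\ell$, so $|X_i\cap Y_j|\le10^{\ell-1}$. Then $|A|\le10^\ell$, a contradiction.

So we may assume that $A'$ is no such union in $N\circ x$, whose order function we call $\lambda'$. Then $\lambda'(A')=\ell$, so $\lambda'=\lambda$ on the subsets of $E\setminus A$ by (1).

Let $\lambda'(X)<k$. One of $X\cap A'$ and $A'\setminus X$ has $\lambda'$-order at least $\ell$. Put $X^*=X\cup A$ if the first does, and $X^*=X\setminus A$ otherwise. Submodularity gives $\lambda(X^*)\le\lambda'(X)$. Let $\sigma'=\{X:X^*\in\sigma\}$.

If $X\cup A$ and $X\setminus A$ both have order $<k$, then both or neither lie in $\sigma$. So $\sigma'$ contains exactly one side of each separation of order $<k$. If three members of $\sigma'$ cover $E-e$, then one of them has $X^*\supseteq A$, and the three sets $X^*$ cover $E$, which is impossible. Finally, $X\in\sigma$ implies $X-e\in\sigma'$, because $(X-e)^*\subseteq X\cup A$. Thus $\sigma'$ contradicts the minimality of $N$.

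If $|E|<k$, all sets would have order $<k$, and $E$ would be small as a union of singletons. So $N$ is $k$-good. ∎

## 3 Patterns

Throughout this section, $\mathcal M$ is a minor-closed class of systems whose uniform members have bounded size.

A *pattern* is a sequence $N_0,N_1,\dots$ of based systems in $\mathcal M$. Each $N_L$ consists of a fixed set of *constants* and $L$ *slices*, each slice being a copy of a fixed finite set of *tracks*. We require that deleting any slice from $N_L$ gives $N_{L-1}$, under the order-preserving identification. We write $a_J$ for the elements of track $a$ in the slices $J$.

Suppose we have based systems in $\mathcal M$, each with a set of constants of fixed size and an ever longer sequence of disjoint tuples of fixed length. By Ramsey's theorem and compactness we can *extract* a pattern, each of whose members is induced in infinitely many of them by the constants and a subsequence of the tuples.

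Two tracks $a,b$ are *tied* if $\operatorname{rk}(a_J,b_J)$ is unbounded. Since rank $k$ is witnessed within $2k$ slices, we then have
$$\operatorname{rk}(a_J,b_J)\ge\lfloor|J|/2\rfloor\quad\text{for all }J.\tag{4}$$
The ties form a graph on the tracks. If the $b$-entry of each tuple is new over the earlier $b$-entries on certain other entries of its own tuple, then $b$ is tied to one of the corresponding tracks.

### 3.1 Uniform systems

**Lemma 3.1.** *There is an $n$ such that for every $d$ there is a $C$ with the following property. If $N\in\mathcal M$ is based and $|Y|\le d$, then $E\setminus Y$ is a union of $C$ sets each of rank $<n$ to $Y$.*

*Proof.* Suppose $\mathcal M$ has no uniform system with $2n_0$ or more elements, and let $n=4n_0$. Consider the matroid $\operatorname{rk}(\cdot,Y)$ on $E\setminus Y$. As in [11], a flat of rank $\rho\ge n$ is covered by the flats of rank $\rho-1$ spanned by a maximal subset in general position. So it suffices to bound the size of such subsets.

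If there is no bound, we obtain a pattern with constants $Y$ and one track, any $\rho$ elements of which have rank $\rho$ to $Y$. Let $X_1,X_2$ be the first and last $\rho$ of $2\rho$ slices. For each partition $(Y_1,Y_2)$ of $Y$,
$$2\lambda(X_1\cup Y_1)\ge\operatorname{rk}(X_1,Y_2)+\operatorname{rk}(X_2,Y_1)=\operatorname{rk}(X_2,Y_2)+\operatorname{rk}(X_2,Y_1)\ge\rho .$$
By Lemma 2.1, some choice removes $Y$ and leaves $\lambda(X_1)\ge2n_0$. Apply it to every member of the pattern. This gives systems $N'_L$ on $L$ elements, and removing any element $e$ of $N'_L$ by $B_e$ gives $N'_{L-1}$. Hence the matroids $N'_L|B$ are uniform, with corank $\min(L,s)$ for some $s\le|Y|$.

Suppose $s\ge n_0$. In $N'_{2s}$, every $X$ with $|X|\le s$ has $B_X$ independent and spanned by $B_{E\setminus X}$. So $\lambda(X)=|X|$ by (1), and $N'_{2s}$ is uniform, a contradiction.

So $s<n_0$. Remove the first $s$ elements of each $N'_{L+s}$ by their other halves. What remains of $B$ is a basis, so we get a pattern without constants, in which $\rho$ elements have rank at least $2n_0-s>n_0$ to $\rho$ later ones. Hence any $n_0$ or fewer elements have full rank to any $\rho$ later ones.

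We claim that $\operatorname{rk}(X,X')=|X|$ for disjoint $X,X'$ with $|X|=|X'|\le n_0$. Let $x\in X$, say, be the last element of $X\cup X'$. By induction, $\operatorname{rk}(X-x,X')=|X|-1$. Among $\rho$ elements following $X\cup X'-x$, one is new over $X-x$ on $X'$. As they all stand in the same position, so is $x$. This proves the claim. The member with $2n_0$ slices is therefore uniform, a contradiction. ∎

Fix this $n$ from now on. In any pattern,
$$\text{a track has rank }<n\text{ from any consecutive slices to everything outside those slices.}\tag{5}$$
Indeed, insert many more slices there and apply Lemma 3.1.

We also need a remark on the $m\times m$ grid. Call $v\in U$ *inner* if the $3\times3$ square centred at $v$ lies in $U$. A *run* is a maximal set of consecutive inner vertices in a row. There are no more runs than non-inner vertices of $U$. Moreover,
$$U\text{ or its complement has at most }30|\partial U|\text{ non-inner vertices.}\tag{6}$$
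To see this, it suffices to show that at most $5|\partial U|$ edges of $\mathbb Z^2$ leave one of the two sets, since each edge lies in six squares. This is clear if $|\partial U|\ge m$. Otherwise some row and some column contain no edge of $\partial U$, and we may assume that they avoid $U$. Then every row or column that meets $U$ contains an edge of $\partial U$, and the bound follows.

### 3.2 Grids from stars

Call a set of tracks *independent* if their elements in one slice have full rank to the constants.

**Lemma 3.2.** *Suppose there is an $\ell$ such that $\mathcal M$ has patterns in which arbitrarily many independent tracks lie within distance $\ell$ of one track in the graph of ties. Then, for some $c$, the class $\mathcal M$ contains $c$-grids of all sizes.*

*Proof.* A breadth-first search tree gives a track $q$ with arbitrarily many disjoint *legs*: paths of equal length, with at most $\ell$ tracks each, that start at a neighbour of $q$ and end in independent tracks.

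We group legs into *bundles* $1,2,\dots$ and choose constants $z_1,z_2,\dots$. Given $z_1,\dots,z_{i-1}$, Lemma 3.1 yields $n$ unused legs whose ends in the first slice have rank $<n$ to these constants. They form bundle $i$. As their ends have rank $n$ to all constants, some $z_i$ is new over $z_1,\dots,z_{i-1}$ on them. The same then holds in every slice.

Now apply Ramsey's theorem and compactness to the bundles. We obtain an array with elements $z_i$, $q_t$ and $a_{i,t}$, where $a$ ranges over the tracks of a bundle. The based system induced by finitely many bundles $i$ and times $t$ lies in $\mathcal M$ and depends only on their numbers. The newness of the $z_i$, and (4) for the ties along the legs, still hold. As in (5):

(∗) Let $Y$ be finite. Consider elements of one kind, each of whose indices is either constant or increases through an interval containing no index of that sort used by $Y$. They have rank $<n$ to $Y$.

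Number the vertices of the $m\times m$ grid row by row, and identify them with bundles. Give every edge $uv$ with $u<v$ a block of $8n^2\ell$ consecutive times, the blocks being disjoint and ordered lexicographically. For each time $t$ of this block take $q_t$ and the elements of bundles $u$ and $v$ at time $t$. The *cell* of $u$ consists of the root $z_u$ and the elements taken for the edges $uv$ with $v>u$. Let $G$ be the system induced by all cells. Their sizes are bounded in terms of $n$ and $\ell$.

*Upper bound.* Let $X$ be the union of the cells of $U$. The cells of a run use only bundles and times that no cell outside $U$ uses. By (∗), each kind of element along a run has rank $<n$ to $E(G)\setminus X$. So $\lambda(X)$ is at most a constant times the number of non-inner vertices of $U$. Now use (6).

*Lower bound.* Let $X$ contain exactly the roots of $U$, and let $uv\in\partial U$.

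Suppose first that, at some time of the block of $uv$, all elements taken lie on one side of $X$. Then $z_u$ or $z_v$ is separated from its bundle at this time. The roots in $X$ that are separated in this way have full rank to $E(G)\setminus X$, and likewise on the other side. So this case occurs for at most $8\lambda(X)$ edges.

Otherwise, at each time of the block, $X$ splits one of the at most $2n\ell$ ties along the legs. So there are tied tracks $a,b$ and a set $J$ of $2n$ times with $a_J\subseteq X$ and $b_J\cap X=\emptyset$. By (4) we have $\operatorname{rk}(a_J,b_J)\ge n$, while $a_J$ has rank $<n$ to the earlier blocks by (∗). Hence some element of $b_J$ is new on $a_J$ over all earlier blocks. This case therefore occurs for at most $\lambda(X)$ edges.

Altogether $|\partial U|\le9\lambda(X)$. ∎

### 3.3 Grids from paths

A *path pattern* is a pattern whose members are words with linking bases, whose constants are $S\cup T$, and whose slices are successive intervals of $F$. Its tracks are $1,\dots,m$, and $H$ has an edge between distinct tracks $a,b$ if and only if $|a-b|=1$.

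**Lemma 3.3.** *There is a $c$ such that every path pattern with $m\ge2$ tracks has a member with a $c$-grid of size $m$ as a minor.*

*Proof.* By Lemma 2.2(4), edges between consecutive tracks cannot occur only within slices. So consecutive tracks can be named $a,b$ in such a way that $a_sb_t$ is an edge whenever $s<t$.

Take the member $N$ with $n+3m$ slices, and divide the last $3m$ slices into $m$ *windows* of three. A *cell* is a track within a window, and its root is its middle element. The tracks are the rows of the grid.

As long as possible, remove an element of $S\cup T$ by a half that is a loop or is not spanned by $F$. This does not change the matroid $N|F$. In the resulting minor $G$ the set $F$ is spanning, so $|E(G)\setminus F|=\lambda_G(F)$. This is less than $nm$ by (5). Thus $G$ has $O(m^2)$ elements.

*Upper bound.* Let $X$ be the union of the cells of $U$. Consider a run in track $a$, occupying the slices $J$. Its cutting halves are spanned by the prefix before $J$ and the linking halves of the tracks $a-1,a,a+1$ in $J$. The other linking halves in $J$ are skew to this set. So by (5), the cutting halves of the run have rank $<n$ modulo the linking halves of these three tracks in $J$, all of which lie in $X$.

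Hence $r(X)-|X|$ is at most $n$ times the number of runs plus three times the number of non-inner vertices. Now use (6).

*Lower bound.* Let $I$ be a union of consecutive windows, and $P$ the union of all earlier slices. Modulo $l(P\cup I)$, the cutting halves of one track in $P\cup I$ form a uniform matroid, of rank $<n$ by (5). So those in the first $n$ slices span the others. Hence $l(I)$ spans $(N/P)|I$, which therefore equals its quotient $(N/(S\cup P))|I$. The fundamental circuits of this minor of $G|F$ are thus given by $H[I]$.

The roots of adjacent cells are joined by a path of $H$ that uses two consecutive tracks, within the windows of these cells. Indeed, with $a,b$ as above, $a_2b_3a_1b_2$ is a path within one window. Two successive roots in track $a$ have a common neighbour $b_6$, and two in track $b$ have a common neighbour $a_1$.

Let $X\subseteq E(G)$ contain exactly the roots of $U$. For each edge of $\partial U$, the set $X$ splits an edge of the corresponding path. Group consecutive windows into pairs, in one of the two possible ways. We can select $|\partial U|/24$ of the split edges so that each lies within a group, and so that distinct ones in the same group use neither equal nor consecutive tracks. The selected edges in a group form an induced matching, so they contribute at least their number to the connectivity of its matroid. By (2), $2\lambda_G(X)\ge|\partial U|/24$. ∎

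## 4 The grid theorem for systems

One direction of Theorem 2 is easy. Every branch-decomposition has an edge with at least a third of the roots, or of all elements, on either side. The argument for (6) shows that $|\partial U|\ge m$ for such a set $U$. So a $c$-grid of size $m$ has branch-width at least $m/c$, and large uniform systems have large branch-width too.

For the other direction, suppose $\mathcal M$ is a counterexample. By Lemmas 3.2 and 3.3 there are $\ell\ge3$ and $m_0$ such that

- **(A)** $\mathcal M$ has no path pattern with $\ell$ or more tracks;
- **(B)** no pattern in $\mathcal M$ has $m_0$ independent tracks within distance $\ell$ of one track.

We shall construct a pattern that violates (B).

### 4.1 Cutting off a few elements

Our main lemma says that a few out of many elements can be cut off from the rest of a system, up to bounded rank, at little cost to the connectivity within a prescribed set. Put $h=n(m_0+1)$.

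**Lemma 4.1.** *For all $r,k$ there is a $K$ with the following property. Let $N\in\mathcal M$ be based, let $R,\Delta\subseteq E$ be disjoint with $|R|\le r$, and let $Q$ be a set of at least $K$ elements outside $R$. Then there are a $k$-subset $Q_0$ of $Q$ and a set $Z\supseteq\Delta\cup Q_0$ disjoint from $R$ such that*

1. *$\operatorname{rk}(Q_0,E\setminus Z)<n$;*
2. *$\kappa_{N-Z-W}(S,T)\ge\kappa_{N-\Delta-W}(S,T)-h$ for all disjoint $S,T,W\subseteq R$.*

*Proof.* Suppose not, and take a non-principal ultraproduct of counterexamples with $|Q|\to\infty$. We use Łoś's theorem and countable saturation. Intervals will always be internal. A *bunch* is a countably infinite subset of $Q$. Its rank to a set is the supremum of the ranks of its finite subsets.

It suffices to prove the following for each triple $S,T,W$.

(†) Every bunch contains a bunch $Q'$ for which there is an internal set $Z\supseteq\Delta\cup Q'$ avoiding $S\cup T$ such that $\operatorname{rk}(Q',E\setminus Z)$ is finite and deleting $Z$ from $N-\Delta-W$ lowers $\kappa(S,T)$ by at most $h$.

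Indeed, apply (†) to all triples in turn, intersect the sets $Z$, and take $R$ out of the intersection. The last bunch has finite rank to the complement of the resulting set $Z$. So some finite $Y\subseteq E\setminus Z$ spans $E\setminus Z$ on this bunch. Lemma 3.1, applied to $Y$, gives $Q_0$, contrary to Łoś's theorem.

*Step 1: reduction to a word.* Starting from $N-\Delta-W$, delete elements outside $S\cup T$ as long as $\kappa(S,T)$ does not drop. By Lemma 2.1 we reach a word, on $S\cup F\cup T$ say, whose cutting halves lie in $B$.

Suppose infinitely many elements of our bunch lie in $F$. By Lemma 3.1, infinitely many of them together have height $<n$. Delete all elements of $F$ that these span on $S\cup T$, and reduce to a word again. By Lemma 2.2(1) this costs less than $n$. So we may assume that the bunch avoids $F$.

Let $B'$ be a basis of $N$ that agrees with $B$ outside the word and is a linking basis on it. Ranks in Steps 2 and 3 refer to $B'$.

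Given a finite set $\Phi\subseteq F$, call an element of $F$ *free* if it is new over $\Phi$ on $S\cup T$. Partition an interval $J\subseteq F$ into finitely many intervals $I$, and take the union of those components of the graphs $H[I]$ that contain a free element. Call this union a *remainder* of $J$. Say that $J$ is *large* for a bunch if every sub-bunch has infinite rank to every remainder of $J$. If a large interval is split in two, one of the parts is large for some sub-bunch.

Two infinite sequences are *tied* if all their corresponding infinite subsequences have infinite rank to each other. A *leg* for a sequence $(q_j)$ is a sequence of paths in $H$, of equal length and lying in disjoint intervals, whose first vertices form a sequence tied to $(q_j)$. The last vertices are its *tips*.

*Step 2: if $F$ is large for a bunch, then some sequence of distinct elements of this bunch has a leg with free tips.* We choose the first vertices $y_1,y_2,\dots$ in turn. Let $Y$ be the set of those chosen so far. Let $J$ be an interval that avoids the intervals used so far and is large for a bunch $Q^*$. By Lemma 3.1 we may assume that $\operatorname{rk}(Q^*,Y)<n$.

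Call an interval $I\subseteq J$ *useful* if some component of $H[I]$ contains both a free element and an element that is new over $Y$ on a finite subset of $Q^*$. We claim that there are two disjoint useful intervals.

Suppose not. The intervals that are useful because of a given finite subset of $Q^*$ form an internal family, and any two of them meet. So they have a common element. By saturation, all useful intervals have a common element. Partition $J$ into this element and the intervals before and after it. The resulting remainder has rank at most $|Y|+1$ to $Q^*$, a contradiction.

So $J$ splits into two intervals that each contain a useful one. We continue with a part that is large for a sub-bunch. In the other part we take $y_j$, new over $Y$, and an induced path from $y_j$ to a free element. As $\operatorname{rk}(Q^*,Y+y_j)\le n$, the element $y_j$ is new over $Y$ on some $n$-subset $Q_j$ of $Q^*$. We drop $Q_j$ from the bunch.

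The paths have bounded length by Lemma 2.2(4), so we may assume their lengths are equal. Every infinite subsequence of $(y_j)$ has infinite rank to the union of the corresponding sets $Q_j$. After passing to a subsequence, one of the $n$ coordinate sequences of the $Q_j$ is therefore tied to $(y_j)$. This completes Step 2.

*Step 3: for some $\Phi$ of height less than $nm_0$, the interval $F$ is not large for some sub-bunch.* Start with $\Phi=\emptyset$. As long as $F$ is large for the current bunch, add a leg by Step 2, and make its sequence $(q_j)$ the current bunch. The earlier legs, reindexed accordingly, are still legs for this sequence. By Lemma 3.1, pass to a subsequence on which the new tips have height $<n$, and add to $\Phi$ fewer than $n$ of them that span the rest on $S\cup T$.

Suppose this produces $m_0$ legs. Pass to a subsequence in which any two of the sequences involved are identical or have no element in common. Extract a pattern with constants $S\cup T$ by the infinite Ramsey theorem, so that tied sequences become tied tracks. The $m_0$ tracks of tips are independent.

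Consider one leg. Its tracks form a pattern of words, possibly after reversing the order of the slices. Join two of these tracks if $H$ has an edge between them. The resulting graph is connected, and joined tracks are tied by Lemma 2.2(3). A shortest path in it is a path pattern, so it has fewer than $\ell$ tracks by (A). Thus all the tracks of tips lie within distance $\ell$ of the track $q$, contradicting (B).

*Step 4: conclusion.* We now have a bunch $Q'$ of finite $B'$-rank to a remainder $F^-$ of $F$. Let $Z=E\setminus(S\cup T\cup F^-)$. The set $F\setminus F^-$ has no free element, so its height is less than $nm_0$. By Lemma 2.2(1) and Step 1, deleting $Z$ lowers $\kappa(S,T)$ by at most $h$.

For finite $Q_1\subseteq Q'$, the bases $B$ and $B'$ induce the same system on $S\cup T\cup F\cup Q_1$. The order of $F^-$ in it is at least $\operatorname{rk}_B(Q_1,F^-)$. It is at most $\operatorname{rk}_{B'}(Q_1,F^-)$ plus the order of $F^-$ in the word, which is finite by Lemma 2.2(2). So $Q'$ has finite $B$-rank to $E\setminus Z$, which proves (†). ∎

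### 4.2 Hubs

Next we build substitutes for the branch sets of a clique minor. The first step is to find many elements with large neighbourhoods.

**Lemma 4.2.** *For all $L,K,k$ there is a based $k$-good system in $\mathcal M$ with disjoint sets $Q,P_1,\dots,P_K$ such that $|Q|=L$ and $\operatorname{rk}(Q,P_j)=L$ for all $j$.*

*Proof.* Let $\mathcal N$ be the class of systems that are minors of $k$-good members of $\mathcal M$ for every $k$. It suffices to find the sets in a based member of $\mathcal N$. By Lemma 2.3, $\mathcal N$ contains a pattern with one track. We show that it contains patterns with arbitrarily many tracks and a connected graph of ties.

Take such a pattern with $t$ tracks and no constants. Realise a very long member of it as an induced subsystem of a $k$-good system, with $k$ large. We choose tuples successively. Let $Y$ be the set of elements used so far. By Lemma 3.1, thin out the remaining slices until each track has rank $<n$ from them to $Y$. Let $U$ be the union of the first $10^{tn}+1$ remaining slices.

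Then $\lambda(U)>tn$, so some track has rank at least $n$ from $U$ to $E\setminus U$. Hence some $y\notin U$ is new over $Y$ on $U$. Take $U+y$ as the next tuple, and discard the slices that meet it.

Extract a pattern from these tuples as $k\to\infty$. The track of the elements $y$ is tied to a track that lies in a copy of the old pattern. So its component has more than $t$ tracks.

A large connected graph has a vertex of large degree or a long induced path. Suppose a track $a$ is tied to $K$ tracks $b^j$. By (4), any $L$ widely spaced elements of $a$ have rank $L$ to each entire track $b^j$, and we are done.

So consider a pattern whose graph of ties is a path with at least $5^LK+2$ tracks. Let $S$ and $T$ be its first and last track in a long member. By (4), $D=\kappa(S,T)$ tends to infinity with the number of slices. After deleting any inner track, however, $\kappa(S,T)$ is bounded, since the tracks on its two sides are not tied.

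Reduce to a word by deleting elements, and take a linking basis. For large $D$, Lemma 2.2(1) shows that the part $F_j$ of each inner track $j$ in $F$ has height at least $D/2$. Choose $Y\subseteq S\cup T$ with $|Y|\le2D$ that spans $S\cup T$ on $F$. For each $j$, some set of at least $|Y|/4$ elements of $Y$ has full rank to $F_j$. For large $D$, averaging gives an $L$-subset $Q$ of $Y$ that lies in $K$ of these sets. ∎

**Lemma 4.3.** *For all $p$ and $K_1,\dots,K_p\ge1$ there is a based system $N\in\mathcal M$ with disjoint sets $Q_1,\dots,Q_p,W_1,\dots,W_p$, where $|Q_i|=n$ and $|W_i|=K_i$, such that*

- **(H1)** *$B_w\in\operatorname{cl}(Q_i\cup B_{W_i-w})$ for all $w\in W_i$;*
- **(H2)** *$\kappa_{N-W}(S,T)\ge\min(|S|,|T|)-ph$ for all disjoint $S,T,W\subseteq W_1\cup\dots\cup W_p$.*

*Proof.* Put $\theta=\sum K_i$ and $g=10^{\theta+ph}$. Take a $k$-good system from Lemma 4.2, with $K=g+1$ and with $L$ and $k$ very large. Choose a set $R_0$ of $4g+1$ further elements.

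Split $Q$ into sets $Q^1,\dots,Q^p$. For each $i$ let $\Lambda^i$ consist of $|Q^i|$ elements from each $P_j$ that have full rank to $Q^i$. Choose the sizes $|Q^i|$ from the last to the first, each large enough for Lemma 4.1 to apply in step $i$ below.

Call a set *light* if it contains fewer than half of the elements of $R_0$. For $Y$ disjoint from $R_0$, let $\tau(Y)$ be the least order of a light set containing $Y$. This is the minimum of $\kappa(Y,R')$ over the majorities $R'$ of $R_0$.

We construct $Q_i$ and $W_i$ for $i=1,\dots,p$ by deleting elements. After step $i$, all $Q^{j}$ and $\Lambda^{j}$ with $j>i$ will still be present, and

- (a) $\tau(W_1\cup\dots\cup W_i)\ge K_1+\dots+K_i-ih$;
- (b) the values of $\kappa$ between subsets of $R_0\cup\bigcup_{j>i}\Lambda^j$ have dropped by at most $ih$.

Since the original system is $k$-good, (b) has two consequences. A light set of order at most $\theta$ contains at most $g$ elements of $R_0$, so the union of two such sets is light. And any $g+1$ elements of a set $\Lambda^j$ with $j>i$ have $\tau\ge\theta$.

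In step $i$, write $N$ for the current system and $W'=W_1\cup\dots\cup W_{i-1}$. Let $R$ consist of $R_0$, the earlier sets $Q_j,W_j$, and the later sets $Q^j,\Lambda^j$. Apply Lemma 4.1 with $\Delta=\emptyset$ to obtain an $n$-set $Q_i\subseteq Q^i$ and a set $Z$.

Let $Z'$ be the set of elements of $Z\setminus Q_i$ that are new over $E\setminus Z$ on $Q_i$. They are also new over $E\setminus(Z'\cup Q_i)$. So by (3), deleting $Z'\setminus W_i$ establishes (H1) for any $W_i\subseteq Z'$. It also maintains (b), by Lemma 4.1(2).

Each $P_j\cap\Lambda^i$ has rank $n$ to $Q_i$, and therefore meets $Z'$. Hence $\tau(W'\cup Z')\ge\theta$. Put $t=\tau_{N-Z'}(W')+K_i$, so that $t\le\theta$. Delete elements of $Z'$ as long as $W'$ together with the rest of $Z'$ has $\tau\ge t$. Let $W_i$ be what remains. Then (a) holds by Lemma 4.1(2). As a deletion lowers $\tau$ by at most 1, we have $|W_i|\ge K_i$.

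No $w\in W_i$ can be deleted. So by (1) there is a light set $X_w\supseteq W'\cup W_i$ of order $t$ whose complement spans $B_w$. Unions of two such sets are light, so by submodularity the intersection $X$ of all the $X_w$ has order $t$ too. Its complement spans $B_{W_i}$. Deleting $W_i$ therefore lowers its order to $t-|W_i|$. This is at least $\tau_{N-Z'}(W')=t-K_i$, so $|W_i|=K_i$.

It remains to check (H2). By (a), every subset $Y$ of $\bigcup W_i$ has $\tau(Y)\ge|Y|-ph$. Of any separation of $N-W$ between $S$ and $T$, one side is light, say the side $X\supseteq S$. Then $\lambda_{N-W}(X)\ge\lambda_N(X\cup W)-|W|\ge|S|-ph$. ∎

### 4.3 Linking the hubs

**Proof of Theorem 2.** Put $m=nm_0$, let $L$ be arbitrary, and let $p=m+L$. Order the pairs $e=(i,j)$ with $i\le m<j\le p$ in any way, and choose integers $K_e$ that decrease very rapidly in this order.

Take $N$ from Lemma 4.3, with each $W_i$ a disjoint union of *blocks*: for every $e=(i,j)$ there are blocks $S_e\subseteq W_i$ and $T_e\subseteq W_j$ of size $K_e$. The elements of the $W_i$ are the *terminals*. We shall change the basis, but never on the terminals.

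We treat the pairs in order. For each $e$ we delete all but subsets $S'_e\subseteq S_e$ and $T'_e\subseteq T_e$, and find a set $Q_e$ of $2n+1$ elements, such that $|T'_e|=n+1$ and
$$B_{T'_e}\subseteq\operatorname{cl}(Q_e\cup B_{S'_e}).\tag{7}$$
Moreover, either $S'_e=Q_e$, or $Q_e$ contains no terminals, $|S'_e|=n+1$ and
$$B_{S'_e}\subseteq\operatorname{cl}(Q_e\cup B_{T'_e}).\tag{8}$$
We maintain (H2) for the blocks not yet treated, with the loss $ph$ growing by $h$ in each step. Relations (7), (8) and (H1) persist when other elements are removed or terminals are deleted.

Consider the pair $e$, and write $S=S_e$ and $T=T_e$. With all other terminals deleted, $D=\kappa(S,T)$ is at least $K_e$ minus a number bounded in terms of $p$, $n$ and $h$. By Lemma 2.1, some choice $P$ for the non-terminals then leaves $\lambda(S)=D$.

Extend the basis halves of the terminals by a maximal subset of $P$ that keeps them independent, and then to a basis $B$. Let $O$ be the set of elements whose half in $P$ is not in $B$. These halves are spanned by $B_{E\setminus O}$, so $\operatorname{rk}(O,O)=0$. The system induced on $S\cup T\cup O$ still has $\kappa(S,T)\ge D$.

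Let $O'\subseteq O$ be maximal with full rank both to $S$ and to $T$. Every element of $O$ is spanned by $O'$ on $S$ or on $T$. Adding those of the second kind to $S$ shows that
$$D\le\operatorname{rk}(S,T)+2|O'| .$$
So there is a set $Q$ of at least $D/4$ elements such that either $Q\subseteq S$ and $Q$ has full rank to $T$, or $Q\subseteq O$ and $Q$ has full rank to both $S$ and $T$.

Let $R$ consist of all terminals outside $S\cup T$, all the $Q_i$, and all earlier sets $Q_{e'}$. Apply Lemma 4.1 to $Q\setminus R$, with $\Delta=S\cup T$ and $k=2n+1$. This is possible since $|R|$ is bounded in terms of $p$, $n$ and the later numbers $K_{e'}$. We obtain $Q_e$ and $Z$.

As $\operatorname{rk}(Q_e,T)=2n+1$ and $\operatorname{rk}(Q_e,E\setminus Z)<n$, there is an $(n+1)$-set $T'_e\subseteq T$ each of whose elements is new on $Q_e$ over the others and $E\setminus Z$. In the first case put $S'_e=Q_e$. In the second, choose $S'_e\subseteq S$ in the same way as $T'_e$. Now delete $Z\setminus(Q_e\cup S'_e\cup T'_e)$. Then (3) gives (7) and, in the second case, (8). Lemma 4.1(2) maintains (H2).

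When all pairs have been treated, take $Q_1\cup\dots\cup Q_m$ as constants. For each $j>m$ form the tuple consisting of $Q_j$ and all the sets $Q_e,S'_e,T'_e$ with $e=(i,j)$. The size of these tuples does not depend on $L$. Let $L\to\infty$ and extract a pattern, in which the same case occurs in all slices for each $i$.

Fix $i\le m$. We speak of the $Q$-tracks, $S$-tracks and $T$-tracks coming from $Q_e,S'_e,T'_e$, and of the $n$ *central* tracks coming from $Q_j$. By (H1) and (3), each element of $T'_e$ is new on $Q_j$ over all the other slices. So every $T$-track is tied to a central track.

By (7) and (3), over any set $J$ of slices the $T$-tracks have rank $(n+1)|J|$ to the $Q$-tracks. So at least $n+1$ of the $2n+1$ $Q$-tracks are tied to a $T$-track. In the first case these are $S$-tracks. In the second, (8) shows that at least $n+1$ of the $Q$-tracks are tied to an $S$-track, so one of them is tied to tracks of both kinds. In either case, some $S$-track $a_i$ lies within distance 3 of a central track.

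By (H1), the element of $a_i$ in a slice is new on $Q_i$ over the elements of the other tracks $a_{i'}$. So $a_1,\dots,a_m$ are independent. As $m=nm_0$, some $m_0$ of them lie within distance 3 of the same central track. This contradicts (B). ∎

## 5 Applications to tangles, matrices and matroids

**Proof of Theorem 3.** The systems that have no minor as in statement 1 form a minor-closed class. By Theorem 2 their branch-width is less than some $k\ge2$. Given a $k$-tangle $\tau$, take the minor $N$ from Lemma 2.3. It has branch-width at least $k$, so it has a minor $G$ as in statement 1. Every $X\in\tau$ contains at most $10^{\lambda(X)}$ elements of $N$, and hence of $G$. ∎

In particular, the elements of $G$ orient by majority vote, exactly as $\tau$ does, every separation whose order $d<k$ satisfies $2\cdot10^d<|E(G)|$.

**Proof of Theorem 4.** Apply Theorem 2 to the minors of the systems of Example 2. It remains to bound the size of a uniform system represented over $GF(q)$.

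Contract both halves of $\lfloor|E|/2\rfloor-2$ elements. The resulting matroid has rank at most 5. Any two further elements have four independent halves in it, by uniformity. So at most $q^5$ elements remain, and $|E|\le2q^5$. ∎

For $GF(2)$, Theorem 4 applies to the pivot-minors of graphs. For matroids, Example 1 gives the following, since a uniform system with $2t$ or $2t+1$ elements then comes from $U_{t,2t}$, $U_{t,2t+1}$ or $U_{t+1,2t+1}$.

**Corollary 5.1.** *A minor-closed class of matroids of unbounded branch-width contains all uniform matroids or, for some $c$, arbitrarily large $c$-grids.* ∎

Finally, Theorem 2 shows that there is a gap in the possible growth of branch-width.

**Corollary 5.2.** *For every minor-closed class of systems of unbounded branch-width there is an $\varepsilon>0$ such that the class has arbitrarily large members of branch-width at least $\varepsilon\sqrt{|E|}$.* ∎

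Planar graphs show that the exponent $1/2$ is best possible.

## 6 An open problem for grids

The constant $c$ in Theorem 2 depends on the class in two ways: through the size of its largest uniform system, and through the length $\ell$ of the legs in Lemma 3.2. We do not know whether either dependence is necessary.

**Problem.** Is there an absolute constant $c$ such that, for every $m$, each system of sufficiently large branch-width has as a minor a uniform system with at least $m$ elements or a $c$-grid of size $m$?
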